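\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Modified scattering for the repulsive Hartree equation\\ of infinite rank with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
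\maketitle

\begin{abstract}
We study the Hartree equation for density operators on $\RR^3$ with repulsive Coulomb interaction and no smallness assumption. For every trace-class datum with a finite second moment, we prove modified scattering in trace norm at a polynomial rate, and the free decay rate of the density in $L^p$ for $p$ up to an absolute exponent $p_0>1$. Near any rotation invariant datum, of any size, a finite fourth moment gives the free decay rate for all $1\le p\le\infty$ and scattering at any rate below $t^{-1}$. The main step is a power gain over the classical pseudoconformal estimate.
\end{abstract}

\section{Introduction}

We are concerned with the large time behavior of solutions to
\begin{equation}\label{Hartree}
\begin{cases}
i\partial_t\gamma=[-\Delta+|x|^{-1}\star\rho,\ \gamma]\\
\gamma_{\vert_{t=0}}=\gamma_0
\end{cases}
\end{equation}
where $\gamma(t)$ is a nonnegative trace-class operator on $L^2(\RR^3)$ and $\rho(t,x)=\gamma(t,x,x)$ is its density.

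For $\gamma=|u\rangle\langle u|$, this is the defocusing Hartree equation
\begin{equation}\label{orbitals}
i\partial_tu=-\Delta u+(|x|^{-1}\star|u|^2)u .
\end{equation}
Small localized solutions of \eqref{orbitals} decay like free waves and scatter after a logarithmic phase correction; see Hayashi and Naumkin \cite{HN}, Kato and Pusateri \cite{KP}, and Pausader and Xie \cite{PX}. For large solutions, the basic tool is the pseudoconformal identity \cite{DF,HO}, which gives
\begin{equation}\label{classical}
\|(x+2it\nabla)u(t)\|_{L^2}^2\lesssim t,\qquad t\ge1 .
\end{equation}
Recently, Xie \cite{Xie} proved modified scattering in $L^2$ for all data $u_0\in H^1$ with $xu_0\in L^2$, also in the presence of external potentials. The error in that theorem is $o(1)$, with no rate, and the rescaled density is controlled through its entropy.

For operators of infinite rank, well-posedness and the analogue of \eqref{classical} can be found in \cite{IZL,Castella}. Small data scattering for short-range interactions is due to Pusateri and Sigal \cite{PS}. The Coulomb case was settled by Nguyen and You \cite{NY}, who proved, for small data and either sign, the free decay of $\rho$ in every $L^p$ and modified scattering at a polynomial rate in Hilbert--Schmidt norm. The small data theory has since been developed for the semiclassical Hartree \cite{Hadama}, Kohn--Sham \cite{KLYY1} and Hartree--Fock \cite{KLYY2} equations.

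Here we remove the smallness assumption in the repulsive case. We show that \eqref{classical} always improves by a power of $t$, and that for rotation invariant states it improves past the scale invariant exponent $1/2$. To our knowledge, the resulting convergence rates and sharp decay estimates for large data are new even in rank one.

\subsection{Main results}

Let $\fS^q$ denote the Schatten classes, and let $\cM^k$ be the set of nonnegative operators for which
\[
\|\gamma\|_{\cM^k}=\|\langle x\rangle^k\gamma\langle x\rangle^k\|_{\fS^1}
\]
is finite. Thus $\gamma\in\cM^k$ means that the density has a finite moment of order $2k$. No derivative is required. The momentum density of $\gamma$ is the density of $\cF\gamma\cF^{-1}$, where $\cF$ is the unitary Fourier transform.

\begin{theorem}\label{thm:general}
There are absolute constants $\delta>0$ and $p_0>1$ with the following property. For every $\gamma_0\in\cM^1$, the global solution of \eqref{Hartree} satisfies
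\begin{equation}\label{decay}
\|\rho(t)\|_{L^p}\lesssim t^{-3(1-1/p)},\qquad t\ge1,
\end{equation}
for $1\le p\le p_0$. Moreover, there is a unique nonnegative $\gamma_\infty\in\fS^1$ such that, with $n_\infty$ its momentum density and $g_\infty=\frac12|k|^{-1}\star n_\infty$,
\begin{equation}\label{modified}
\big\|\gamma(t)-e^{-i(-t\Delta+g_\infty(-i\nabla)\log t)}\,\gamma_\infty\,e^{i(-t\Delta+g_\infty(-i\nabla)\log t)}\big\|_{\fS^1}\lesssim t^{-\delta},\qquad t\ge1 .
\end{equation}
The implicit constants depend only on a bound for $\|\gamma_0\|_{\cM^1}$.
\end{theorem}

The second theorem reaches the whole range of $p$, with the vacuum of \cite{NY} replaced by an arbitrary rotation invariant state.

\begin{theorem}\label{thm:radial}
Let $\gamma_*\in\cM^1$ commute with rotations. There is $\varepsilon>0$ such that the following holds for every $\gamma_0\in\cM^1$ with $\|\gamma_0-\gamma_*\|_{\cM^1}\le\varepsilon$.
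\begin{itemize}
\item[(i)] The estimate \eqref{decay} holds for all $1\le p<3$, and \eqref{modified} holds for all $\delta<1/2$.
\item[(ii)] If also $\gamma_0\in\cM^2$, then \eqref{decay} holds for all $1\le p\le\infty$, and \eqref{modified} holds for all $\delta<1$.
\end{itemize}
The implicit constants may depend on $\gamma_0$, $p$ and $\delta$.
\end{theorem}

In each case we show that $(2t)^3\rho(t,2t\,\cdot)\to n_\infty$ in $L^p$, so the rate in \eqref{decay} is exact when $\gamma_0\neq0$.

\begin{remark}
We do not prove \eqref{decay} up to $p=\infty$ for all large data without symmetry. The constants $\delta$ and $p_0-1$ in Theorem \ref{thm:general} are small, and we have not computed them. The proof shows that the conclusions of Theorem \ref{thm:radial} hold for any solution that satisfies \eqref{apriori} below with an exponent $\delta_0>1/2$.
\end{remark}

\begin{remark}
The repulsive sign is necessary, since the attractive equation has radial standing waves \cite{Lieb}. The hypothesis in \cite{NY} is that $\gamma_0$ is trace class and that $\langle x\rangle^k\gamma_0\langle x\rangle^k$ and $\langle\nabla\rangle^k\gamma_0\langle\nabla\rangle^k$ are small in $\fS^2$, with $k=2$. In finite rank such data lie in $\cM^2$. In infinite rank the classes are not nested: finiteness of these two norms implies $\gamma_0\in\cM^1$ when $k>5/2$, because then $(-\Delta+|x|^2)^{(1-k)/2}\in\fS^4$.
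\end{remark}

We now fix the notion of solution and state the a priori estimate behind both theorems. Let $(e_j)$ be an orthonormal basis of $L^2$ and put $u_{0,j}=\langle x\rangle^{-1}(\langle x\rangle\gamma_0\langle x\rangle)^{1/2}e_j$. Then $\gamma_0=\sum_j|u_{0,j}\rangle\langle u_{0,j}|$, and the $\ell^2$-valued function $u_0=(u_{0,j})$ satisfies $\|\langle x\rangle^ku_0\|_{L^2}^2=\|\gamma_0\|_{\cM^k}$. By the inequality $\|A^{1/2}-B^{1/2}\|_{\fS^2}^2\le\|A-B\|_{\fS^1}$ of \cite{PoSt}, the function $\langle x\rangle u_0\in L^2$ depends continuously on $\gamma_0\in\cM^1$. The solution of \eqref{Hartree} is $\gamma(t)=\sum_j|u_j(t)\rangle\langle u_j(t)|$, where $u$ is the $\ell^2$-valued solution of \eqref{orbitals}. It does not depend on the chosen decomposition of $\gamma_0$.

The Cauchy theory for \eqref{orbitals} is standard (see \cite{Castella}). It follows from Strichartz estimates and
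\[
\|(|x|^{-1}\star\langle f_1,f_2\rangle)f_3\|_{L^2}\lesssim\|f_1\|_{L^2}\|f_2\|_{L^3}\|f_3\|_{L^3},
\]
with inner products antilinear in the first argument. There is a unique global solution in $C_tL^2\cap L^4_{t,\mathrm{loc}}L^3$, the mass is conserved, and the local existence time depends only on the mass. The operators $\nabla$ and $x+2it\nabla$ commute with $i\partial_t+\Delta$ and obey a Leibniz rule on the nonlinearity. Hence the $L^2$ norms built from them propagate on bounded time intervals, with continuous dependence on the data. In particular, Schwartz data give Schwartz solutions.

For $t\ge1$, define $v$, $n$ and $\phi$ by
\begin{equation}\label{def-v}
u(t,x)=(2it)^{-3/2}e^{i|x|^2/4t}\,v\Big(t,\frac{x}{2t}\Big),\qquad n=|v|^2,\qquad\phi=|y|^{-1}\star n .
\end{equation}
Then $n(t,y)=(2t)^3\rho(t,2ty)$ and $\|\nabla v\|_{L^2}=\|(x+2it\nabla)u\|_{L^2}$. If $\gamma_0\in\cM^k$ with $k=1,2$, then $v\in C([1,\infty);H^k)$. With $j=\Im\langle v,\nabla v\rangle$, we have
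\begin{equation}\label{eq-v}
i\partial_tv=-\frac1{4t^2}\Delta v+\frac1{2t}\phi v,\qquad\partial_tn+\frac1{2t^2}\dv j=0 .
\end{equation}
The pseudoconformal identity reads
\begin{equation}\label{pc}
t\frac{d}{dt}(K+P)=-K,\qquad K=\frac1{2t}\|\nabla v\|_{L^2}^2,\qquad P=\frac12\int\phi n=\frac1{8\pi}\|\nabla\phi\|_{L^2}^2 .
\end{equation}
By Hardy's inequality, $E_1=K(1)+P(1)$ is bounded in terms of $\|\gamma_0\|_{\cM^1}$. We shall prove that, for absolute constants $C$ and $\delta_0\in(0,1)$,
\begin{equation}\label{apriori}
\|\nabla v(t)\|_{L^2}^2\le CE_1\,t^{1-\delta_0}.
\end{equation}

Since $P$ has a positive limit, \eqref{pc} gives no rate by itself. We therefore subtract from $P$ the part carried by densities $n\ll t$, and check that the remaining energy still decreases. Its dissipation controls everything except the potential energy at densities $n\gg t$. That last part is small on average in time, by Serre's compensated integrability \cite{Serre1}, and a hole-filling argument in the spirit of Widman \cite{Widman} gives \eqref{apriori}. Compensated integrability was applied to the Vlasov--Poisson system in \cite{Serre2,Wang}; see also \cite{CY}. For rotation invariant states we use instead an explicit functional of the enclosed mass. The outcome is a quantum counterpart of Horst's decay theorem for symmetric plasmas \cite{Horst}.

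Section \ref{sec-density} bounds the energy at high density, and Section \ref{sec-energy} contains the estimates on $\nabla v$. The limiting profile is obtained in Section \ref{sec-ansatz}, and the theorems are proved in Section \ref{sec-proof}.

\section{Density estimates}\label{sec-density}

In this section $v$ is a nonzero Schwartz solution, and all implicit constants are absolute. We write $B_R=B(0,R)$ and $n(D)=\int_Dn$. Let
\[
k_r(y)=\frac{r}{\pi^2(r^2+|y|^2)^2},\qquad n_r=k_r\star n ,
\]
so that $k_r$ is the Poisson kernel. From its formula, $r^3n_r$ is nondecreasing in $r$, $n_r/r$ is nonincreasing in $r$, and
\begin{equation}\label{poisson}
\phi=4\pi\int_0^\infty n_r\,r\,dr,\qquad|\nabla k_r|\le\frac2rk_r,\qquad n_r(y)\lesssim\sum_{i\ge0}2^{-i}\,\frac{n(B(y,2^ir))}{(2^ir)^3}.
\end{equation}
Set $\beta(z)=1-(1-\frac12\sqrt z)_+^2$. This function is nondecreasing, comparable to $\min\{\sqrt z,1\}$, and equal to $1$ for $z\ge4$. For $\lambda,\Lambda>0$, define three functions of $y$:
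\begin{equation}\label{def-G}
\begin{gathered}
\cG_\lambda=2\pi\int_0^\infty n_r\,\beta(\lambda n_r)\,r\,dr,\\
\cW_\lambda=\int_{\{\lambda n_r\le1\}}\lambda^{1/2}n_r^{3/2}\,r\,dr,\qquad
\cH_\Lambda=\int_{\{n_r>\Lambda\}}n_r\,r\,dr .
\end{gathered}
\end{equation}
The first is the part of the potential that we keep in the energy, the second will appear in the dissipation, and the third comes from high densities.

\begin{lemma}\label{lem-pointwise}
At every point $y$,
\begin{equation}\label{pointwise}
\Big(\int_0^\infty\min\{\lambda n_r,1\}\,dr\Big)^2\lesssim\lambda\cW_\lambda\lesssim\lambda\cG_\lambda,\qquad
\cG_\lambda\lesssim(1+\lambda\Lambda)\cW_\lambda+\cH_\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma=\sup_{r>0}r\min\{\lambda n_r,1\}^{3/4}$. Given $r$, let $r_1\ge r$ be the first radius with $\lambda n_{r_1}\le1/2$, so that $\lambda n_{r_1}=\min\{\lambda n_r,1/2\}$. For $r_2\in[r_1,2r_1]$ we have $\frac18\lambda n_{r_1}\le\lambda n_{r_2}\le1$. Integration over this interval shows that $\sigma^2\lesssim\lambda\cW_\lambda$. The first inequality follows, since
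\[
\int_0^\infty\min\{\lambda n_r,1\}\,dr\le\int_0^\infty\min\{(\sigma/r)^{4/3},1\}\,dr=4\sigma .
\]
The second is clear. For the third, note that $\lambda n_r>1$ forces $r\le\sigma$. The radii with $1/\lambda<n_r\le\Lambda$ thus contribute at most $\pi\Lambda\sigma^2$ to $\cG_\lambda$.
\end{proof}

The next lemma says that the Coulomb stress of a positive density cannot be concentrated in one direction.

\begin{lemma}\label{lem-rank}
Let $f\ge0$ be bounded and integrable. For every unit vector $e$ and every $d>0$,
\[
\frac1d\iint_{|y-y'|\le d}f(y)f(y')\,dy\,dy'\lesssim\iint\frac{|y-y'|^2-((y-y')\cdot e)^2}{|y-y'|^3}f(y)f(y')\,dy\,dy' .
\]
\end{lemma}

\begin{proof}
By scaling and rotation, take $d=1$ and $e=e_1$. The kernel on the right is $\partial_1^2|z|\ge0$, whose Fourier transform is a positive multiple of $\xi_1^2/|\xi|^4$. Multiplying the kernel by $e^{-|z|^2}$ decreases the integral. It also convolves the Fourier transform with a Gaussian, which makes it continuous and strictly positive. So the right side is at least $c\int_{|\xi|\le1}|\widehat f|^2$. Now choose a Schwartz function $\psi\ge\one_{B_1}$ with $\widehat\psi$ supported in $B_1$. The left side is at most $\int f\,(\psi\star f)\lesssim\int_{|\xi|\le1}|\widehat f|^2$.
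\end{proof}

We use the following case of Serre's inequality \cite[Theorem 2.3]{Serre1}. If $\mathbf A$ is a smooth, compactly supported field of symmetric positive semidefinite $4\times4$ matrices on $\RR^4$, then
\begin{equation}\label{serre}
\int_{\RR^4}(\det\mathbf A)^{1/3}\lesssim\|\operatorname{Div}\mathbf A\|_{L^1(\RR^4)}^{4/3},
\end{equation}
where the divergence is taken row by row. Let $I=[-\frac12,-\frac1{16}]$ and $I'=[-\frac14,-\frac18]$.

\begin{lemma}\label{lem-local}
Let $\hbar>0$, and let $v(s,y)$ be a Schwartz solution on $I\times\RR^3$ of
\begin{equation}\label{eq-h}
i\hbar\partial_sv=-\frac{\hbar^2}2\Delta v+a\phi v,\qquad a=\frac1{2|s|}\in[1,8].
\end{equation}
Assume that
\begin{equation}\label{hyp-local}
\int_I\int_{B_R}\big(\hbar^2|\nabla v|^2+n\,\cG_1\big)\,dy\,ds\le R^5\qquad\text{for all }R\ge1 .
\end{equation}
Then, for all $\Lambda$ larger than an absolute constant $\Lambda_0$, and uniformly in $\hbar$,
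\[
\int_{I'}\int_{B_1}n\,\cH_\Lambda\,dy\,ds\lesssim\Lambda^{-1/36}.
\]
\end{lemma}

\begin{proof}
Put $J=\hbar\Im\langle v,\nabla v\rangle$ and $\Pi_{il}=\hbar^2\Re\langle\partial_iv,\partial_lv\rangle$. The local conservation laws are
\begin{equation}\label{laws}
\partial_sn+\dv J=0,\qquad\partial_sJ+\dv\Pi=\frac{\hbar^2}4\nabla\Delta n-an\nabla\phi .
\end{equation}

\emph{Step 1: the mass.} Let $R\ge1$. At a time when $n(B_R)\ge R^3$, we have $n_r\gtrsim1$ on $B_R$ for $R\le r\le2R$, and so $\cG_1\gtrsim R^2$ on $B_R$. Thus \eqref{hyp-local} gives $\int_In(B_R)\,ds\lesssim R^3$. If $\chi_R$ is a cutoff equal to $1$ on $B_R$ and supported in $B_{2R}$, then
\[
\Big|\frac d{ds}\int\chi_Rn\Big|\lesssim\int_{B_{2R}}\big(n+R^{-2}\hbar^2|\nabla v|^2\big),
\]
and the integral of the right side over $I$ is $O(R^3)$. Therefore
\begin{equation}\label{mass}
\sup_{s\in I}n(B_R)\lesssim R^3\quad(R\ge1),\qquad n_r(y)\lesssim1+r^{-3}\quad(y\in B_5,\ r>0).
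\end{equation}
The second bound follows from \eqref{poisson} for $r\ge1$, and from the monotonicity of $r^3n_r$ for $r\le1$.

\emph{Step 2: the force.} We write the short-range part of the force as the divergence of a positive tensor, as in \cite{IK,Serre2}. Let
\[
S(y)=\frac12\int_{|z|\le1}\frac{z\otimes z}{|z|^3}\int_0^1n(y+\theta z)\,n(y-(1-\theta)z)\,d\theta\,dz,\qquad F(y)=\int_{|z|>1}\frac z{|z|^3}\,n(y-z)\,dz .
\]
The operator $z\cdot\nabla_y$ acts on the product of the two densities as $\partial_\theta$. Hence $-n\nabla\phi=-\dv S+nF$. For $y\in B_5$, \eqref{mass} and Lemma \ref{lem-pointwise} give
\[
\int_{|z|\le1}\frac{n(y-z)}{|z|}\,dz\lesssim\int_0^2n_r\,r\,dr\lesssim1+\cG_1,\qquad
|F|\lesssim\int_1^\infty n_r\,dr\lesssim\int_1^\infty\min\{n_r,1\}\,dr\lesssim\cG_1^{1/2}.
\]
Consequently,
\begin{equation}\label{budget}
\int_I\int_{B_4}\big(n+|J|+\tr\Pi+\tr S+n|F|\big)\,dy\,ds\lesssim1 .
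\end{equation}

\emph{Step 3: one scale.} We claim that
\begin{equation}\label{onescale}
\cP(d):=\frac1d\int_{I'}\int_{B_1}n(y)\,n(B(y,d))\,dy\,ds\lesssim d^{1/12}+d^2\qquad\text{for all }d>0 .
\end{equation}
For $d\ge1/64$ this follows from \eqref{mass}, so let $d<1/64$. If $D$ is a ball of radius comparable to $\epsilon$, the H\"older and Sobolev inequalities give
\begin{equation}\label{sobolev}
n(B(y,d)\cap D)\lesssim d^2\int_D\big(|\nabla v|^2+\epsilon^{-2}n\big).
\end{equation}
When $\hbar\ge1$, we take $D=B_2$ and obtain $\cP(d)\lesssim d$. From now on let $\hbar<1$, and set
\[
\epsilon=\max\{d,\hbar\}^{2/3},\qquad\text{so that}\qquad4d\le\epsilon\le1,\qquad\hbar^2\le\epsilon^3 .
\]
Fix a smooth $\varphi\ge\one_{B_{1/2}}$ supported in $B_1$, and let $\varphi_\epsilon=\epsilon^{-3}\varphi(\cdot/\epsilon)$. Fix also a smooth $\chi(s,y)\ge0$, supported in the interior of $I\times B_3$ and equal to $1$ on $I'\times B_2$. We apply \eqref{serre} to $\chi\mathbf A$, where
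\[
\mathbf A=\varphi_\epsilon\star\begin{pmatrix}n&J^T\\ J&\Pi+aS+\epsilon(\tr S)\,\mathrm{Id}\end{pmatrix}.
\]
The matrix formed by $n,J,\Pi$ is the real Gram matrix of $v$ and $-i\hbar\nabla v$, so $\mathbf A\ge0$. By \eqref{laws},
\[
\operatorname{Div}\mathbf A=\Big(0,\ \frac{\hbar^2}4\nabla\Delta\varphi_\epsilon\star n+a\,\varphi_\epsilon\star(nF)+\epsilon\nabla\varphi_\epsilon\star\tr S\Big).
\]
Since $\hbar^2\le\epsilon^3$, \eqref{budget} gives $\|\operatorname{Div}(\chi\mathbf A)\|_{L^1}\lesssim1$. Hence $\int_{I'}\int_{B_2}(\det\mathbf A)^{1/3}\lesssim1$.

To bound the determinant from below at $x\in B_2$, let $D=B(x,\epsilon/2)$ and
\[
m(s,x)=n(D),\qquad\sigma(s,x)=\frac1d\iint_{D\times D}\one_{|y-y'|\le d}\,n(y)n(y')\,dy\,dy' .
\]
As $D$ is convex and has diameter at most $1$,
\[
(\varphi_\epsilon\star S)(x)\ge\frac1{2\epsilon^3}\iint_{D\times D}\frac{(y-y')\otimes(y-y')}{|y-y'|^3}\,n(y)n(y')\,dy\,dy' .
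\]
Apply Lemma \ref{lem-rank} with $f=n\one_D$ and $e$ a top eigenvector of the matrix on the right. The sum of its two other eigenvalues is $\gtrsim\epsilon^{-3}\sigma$. So $\varphi_\epsilon\star S$ has two eigenvalues $\gtrsim\epsilon^{-3}\sigma$. Taking the Schur complement of the first entry of $\mathbf A$, we find
\[
\det\mathbf A\ge(\varphi_\epsilon\star n)\det\big(\varphi_\epsilon\star(S+\epsilon(\tr S)\,\mathrm{Id})\big)\gtrsim\epsilon^{-3}m\cdot\epsilon\,(\epsilon^{-3}\sigma)^3 .
\]
We have proved that
\begin{equation}\label{gain}
\int_{I'}\int_{B_2}\Big(\frac m{\epsilon^2}\Big)^{1/3}\sigma\,\frac{dx}{\epsilon^3}\,ds\lesssim1 .
\end{equation}

A pair $y,y'$ with $|y-y'|\le d$ lies in $D$ whenever $|x-y|<\epsilon/4$. Thus $\cP(d)\lesssim\int_{I'}\int_{B_2}\sigma\,\epsilon^{-3}dx\,ds$. By \eqref{gain}, the region $m>d^{-1/4}\epsilon^2$ contributes $O(d^{1/12})$. On the rest we use either $\sigma\le m^2/d$ or, from \eqref{sobolev}, $\sigma\lesssim md\int_D(|\nabla v|^2+\epsilon^{-2}n)$. By \eqref{budget} and $\hbar\le\epsilon$, this region contributes at most a constant times
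\[
d^{-1/4}\,\epsilon^2\min\{d^{-1},d\hbar^{-2}\}\le d^{-1/4}d^{1/3}=d^{1/12}.
\]
Indeed, $\epsilon^2/d=d^{1/3}$ if $\hbar\le d$, while $\epsilon^2d\hbar^{-2}=d\hbar^{-2/3}\le d^{1/3}$ if $\hbar\ge d$. This proves \eqref{onescale}.

\emph{Step 4: summation.} By \eqref{poisson} and \eqref{onescale}, for $r\le1$,
\[
r^2\int_{I'}\int_{B_1}n\,n_r\,dy\,ds\lesssim\sum_{i\ge0}2^{-3i}\,\cP(2^ir)\lesssim r^{1/12}.
\]
If $\Lambda$ is large and $n_r(y)>\Lambda$ with $y\in B_1$, then $r\le C\Lambda^{-1/3}\le1$ by \eqref{mass}. Integrating against $dr/r$ over these radii proves the lemma.
\end{proof}

\begin{lemma}\label{lem-high}
Let $v$ solve \eqref{eq-v}. For $T\ge1$ and $\Lambda\ge\Lambda_0$,
\[
\int_{2T}^{4T}\int n\,\cH_{\Lambda T}\,dy\,\frac{dt}t\lesssim\Lambda^{-1/36}\sup_{T\le t\le8T}\Big(K+\int n\,\cG_{1/T}\,dy\Big).
\]
\end{lemma}

\begin{proof}
The variable $s=-T/(2t)$ maps $[T,8T]$ onto $I$ and $[2T,4T]$ onto $I'$, and $ds$ is comparable to $dt/t$. Let
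\[
e(y)=\int_I\big(T^{-1}|\nabla v|^2+n\,\cG_{1/T}\big)\,ds .
\]
This function is continuous, and $\int e$ is bounded by a constant times the supremum in the statement. Where $e(y)=0$, we have $n(t,y)=0$ for all $t\in[T,8T]$. Where $e(y_0)>0$, let $\ell=\ell(y_0)$ be the largest radius with
\[
\int_{B(y_0,\ell)}e=T^2\ell^5 .
\]
These radii are positive and uniformly bounded, and $\int_{B(y_0,r)}e\le T^2r^5$ for $r\ge\ell$.

The function $\tilde v(s,y)=T^{-1/2}v(t,y_0+\ell y)$ solves \eqref{eq-h} with $\hbar=1/(T\ell^2)$. Under this scaling, $T^{-1}|\nabla v|^2$, $n\,\cG_{1/T}$ and $n\,\cH_{\Lambda T}$ equal $T^2\ell^2$ times $\hbar^2|\nabla\tilde v|^2$, $\tilde n\,\tilde\cG_1$ and $\tilde n\,\tilde\cH_\Lambda$, respectively. So \eqref{hyp-local} holds for $\tilde v$, and Lemma \ref{lem-local} yields
\[
\int_{I'}\int_{B(y_0,\ell)}n\,\cH_{\Lambda T}\,dy\,ds\lesssim\Lambda^{-1/36}\,T^2\ell^5=\Lambda^{-1/36}\int_{B(y_0,\ell)}e .
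\]
By Besicovitch's theorem, a subfamily of these balls covers $\{e>0\}$ with bounded overlap. Summing over it completes the proof.
\end{proof}

\section{Energy estimates}\label{sec-energy}

It suffices to prove Lemmas \ref{lem-general} and \ref{lem-radial} below for Schwartz solutions. Indeed, we may mollify and truncate $u_0$ with radial functions, which preserves any rotation invariance of $\gamma_0$, and then use continuous dependence. The constants in the first three lemmas are absolute.

\begin{lemma}\label{lem-general}
The estimate \eqref{apriori} holds for every $\gamma_0\in\cM^1$.
\end{lemma}

\begin{proof}
Let $\lambda=A/t$, with $A\ge8$ to be chosen, and set
\[
\cL(t)=K+\int n\,\cG_\lambda\,dy,\qquad W(t)=\int n\,\cW_\lambda\,dy .
\]
By \eqref{poisson}, we have $\cL=K+P-\Phi$, where
\[
\Phi=2\pi\iint n\,\Gamma(n_r)\,r\,dr\,dy\ge0,\qquad\Gamma(z)=z\big(1-\tfrac12\sqrt{\lambda z}\big)_+^2 .
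\]
Using \eqref{eq-v} and \eqref{pc}, we compute
\begin{equation}\label{dL}
t\cL'=-K-\int n\,\lambda\partial_\lambda\cG_\lambda\,dy-\frac1{2t}\int\nabla\psi\cdot j\,dy,
\end{equation}
in which
\[
\psi=\frac{\delta\Phi}{\delta n}=2\pi\int_0^\infty\Big(\Gamma(n_r)+k_r\star\big(n\Gamma'(n_r)\big)\Big)\,r\,dr .
\]
Since $z\beta'(z)\ge\frac14\sqrt z\,\one_{z\le1}$, we have $\lambda\partial_\lambda\cG_\lambda\ge\cW_\lambda$.

Next, $|\Gamma'(n_r)|\lesssim\one_{\Omega_r}$, where $\Omega_r=\{y:\lambda n_r(y)\le4\}$. A cube of side $r$ that meets $\Omega_r$ has mass $O(r^3/\lambda)$. It follows that $k_r\star(n\one_{\Omega_r})\lesssim\min\{n_r,1/\lambda\}$. By \eqref{poisson} and Lemma \ref{lem-pointwise},
\[
|\nabla\psi|\lesssim\int_0^\infty\min\{n_r,1/\lambda\}\,dr\lesssim(\cW_\lambda/\lambda)^{1/2}.
\]
As $|j|\le|v||\nabla v|$, the last term in \eqref{dL} is $O(A^{-1/2}\sqrt{KW})$. We fix $A$ so large that
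\begin{equation}\label{monotone}
t\cL'\le-\tfrac12(K+W).
\end{equation}

Let $T\ge1$. On $[T,8T]$ we have $\lambda\ge1/T$, so the supremum in Lemma \ref{lem-high} is at most $\cL(T)$. That lemma and \eqref{pointwise} give
\[
\cL(4T)\lesssim\int_{2T}^{4T}\cL\,\frac{dt}t\lesssim A\Lambda\int_{2T}^{4T}(K+W)\,\frac{dt}t+\Lambda^{-1/36}\cL(T).
\]
Fix $\Lambda$ large and use \eqref{monotone}. For an absolute constant $C_1$, we obtain
\[
\cL(4T)\le C_1\big(\cL(T)-\cL(4T)\big)+\tfrac12\cL(T),\qquad\text{that is,}\qquad\cL(4T)\le\frac{C_1+1/2}{C_1+1}\,\cL(T).
\]
By iteration, $K(t)\le\cL(t)\lesssim t^{-\delta_0}\cL(1)$ for some $\delta_0\in(0,1)$. Finally, $\cL(1)\le E_1$.
\end{proof}

Suppose now that $\gamma_0$ commutes with rotations. By uniqueness so does $\gamma(t)$, and hence $n$ and $\phi$ are radial, although $v$ need not be. Put $\tau=\log t$, $h=1/(2t)$ and $r=|y|$, and regard $\mathbf v(r)=2^{-1/2}\,r\,v(r\,\cdot)$ as an element of $L^2(S^2;\ell^2)$. With primes denoting derivatives in $r$, let
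\[
\mu=\|\mathbf v\|^2,\quad J=\Im\langle\mathbf v,\mathbf v'\rangle,\quad\Pi=\|\mathbf v'\|^2,\quad\Theta=r^{-2}\|\nabla_{S^2}\mathbf v\|^2,\quad m=\int_0^r\mu,\quad F=\frac m{r^2}.
\]
Until the end of Lemma \ref{lem-radial}, integrals are over $0<r<\infty$. We have $\int(\Pi+\Theta)=\frac12\|\nabla v\|_{L^2}^2$ and, by Cauchy--Schwarz,
\begin{equation}\label{CS}
\mu\Pi\ge J^2+\tfrac14(\mu')^2 .
\end{equation}
Equation \eqref{eq-v} becomes $i\partial_\tau\mathbf v=-\frac h2(\partial_r^2+r^{-2}\Delta_{S^2})\mathbf v+\frac12\phi\mathbf v$, and $-\frac12\phi'=F$ by Newton's theorem. Therefore
\begin{equation}\label{radial-laws}
\partial_\tau m=-hJ,\qquad\partial_\tau J+h\big(\Pi-\tfrac14\mu''\big)'=\frac{h\Theta}r+F\mu,\qquad\frac d{d\tau}\int\tfrac12(\Pi+\Theta)=\int FJ .
\end{equation}
Define
\[
\ell=(120\,hm)^{1/3},\qquad z=\frac\ell{\ell+r},\qquad w=1-z,\qquad Y=\ell z^2,\qquad U=\frac mr\,z^3 .
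\]
We view $Y$ and $U$ as functions of $(\tau,r,m)$, with partial derivatives denoted by subscripts. Thus $Y'=Y_r+\mu Y_m$. One has $Y_m\ge0$ and
\begin{equation}\label{partials}
Y_\tau=-\tfrac13(1+2w)Y,\qquad Y_r=-2z^3,\qquad U_\tau=-wU,\qquad U_r=-(1+3w)z^3F .
\end{equation}

\begin{lemma}\label{lem-virial}
For Schwartz solutions with rotation invariant $\gamma_0$, in the sense of distributions in $\tau$,
\[
\frac d{d\tau}\int YJ\ge\int\Big(Y_\tau J+YF\mu-h\big(2z^3+\tfrac14\big)\Pi\Big).
\]
\end{lemma}

\begin{proof}
We may replace $m$ by $m+\epsilon$ in the definition of $\ell$, because the time-integrated inequality passes to the limit $\epsilon\to0$ by dominated convergence. Then $\ell$ is smooth and positive. We use \eqref{radial-laws} and integrate by parts. Since $\mu(0)=\mu'(0)=0$, the only boundary term is $hY(\Pi-\frac14\mu'')|_{r=0}=\frac h2Y\Pi|_{r=0}\ge0$. Dropping it and the term with $\Theta$, we get
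\[
\frac d{d\tau}\int YJ\ge\int\Big(Y_\tau J+YF\mu+hY_r\Pi+hY_m(\mu\Pi-J^2)+\frac h4Y''\mu'\Big).
\]
By \eqref{CS}, it remains to show that
\begin{equation}\label{quantum}
\cR:=\int\big(Y_m(\mu')^2+Y''\mu'\big)\ge-\frac14\int_{\{\mu>0\}}\frac{(\mu')^2}\mu .
\end{equation}

Let $\xi=r/\ell$, $\alpha=\ell'\ge0$ and $\theta=2\alpha^2+\ell\alpha'$, so that $z=1/(1+\xi)$. With $c=1/(40h)$, we have $\mu=c\ell^2\alpha$ and $\mu'=c\ell\theta$. Setting $\eta=(1+3\xi)z^3$, we find
\[
Y_m=\frac\eta{c\ell^2},\qquad\ell Y''=6z^4(1-\xi\alpha)^2+\eta(\theta-2\alpha^2),\qquad\frac{(\mu')^2}\mu=c\,\frac{\theta^2}\alpha .
\]
Hence, with $\zeta=\eta-3\xi^2z^4=(1+4\xi)z^4$,
\[
\frac\cR c=\int\big(2\eta\theta^2-2\zeta\alpha^2\theta-12\xi z^4\alpha\theta+6z^4\theta\big).
\]
For $k\ge1$ and a smooth bounded function $f(\xi)$, the integral of $(\ell f\alpha^k)'$ vanishes. This means that
\begin{equation}\label{ibp}
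k\int f\alpha^{k-1}\theta=\int\Big(\big((2k-1)f+\xi f_\xi\big)\alpha^{k+1}-f_\xi\,\alpha^k\Big).
\end{equation}
In particular,
\begin{align*}
\int6z^4\theta&=\int z^5\big(6(1-3\xi)\alpha^2+24\alpha\big),\\
\int12\xi z^4\alpha\theta&=\int z^5\big(24\xi\alpha^3-6(1-3\xi)\alpha^2\big),\\
3\int\zeta\alpha^2\theta&=\int z^5\big((5+25\xi+8\xi^2)\alpha^4+12\xi\alpha^3\big).
\end{align*}
Moreover, $2\eta\theta^2\ge4\zeta\alpha^2\theta-2\zeta^2\alpha^4/\eta$ and $\zeta^2/\eta\le(1+6\xi)z^5$. Since $\frac23(5+25\xi)\ge2(1+6\xi)$, these facts give
\begin{align*}
\frac\cR c&\ge\int z^5\Big(\tfrac{16}3\xi^2\alpha^4-16\xi\alpha^3+12\alpha^2+24\alpha-36\xi\alpha^2\Big)\\
&=\int z^5\Big(\tfrac43\alpha^2(2\xi\alpha-3)^2+\tfrac32\alpha(4-3\xi\alpha)^2-\tfrac{27}2\xi^2\alpha^3\Big)\ge-\frac12\int\alpha^3 .
\end{align*}
In the last step we used $\xi^2z^5=w^2z^3\le\frac{108}{3125}<\frac1{27}$. Finally, \eqref{ibp} with $k=2$ and $f=1$ reads $3\int\alpha^3=2\int\alpha\theta$. By Cauchy--Schwarz, $\int\alpha^3\le\frac49\int_{\{\alpha>0\}}\theta^2/\alpha$. This proves \eqref{quantum}, with $\frac29$ in place of $\frac14$.
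\end{proof}

\begin{lemma}\label{lem-radial}
There is an absolute constant $b_0\in(0,\frac12)$ such that $\|\nabla v(t)\|_{L^2}^2\lesssim E_1t^{b_0}$ whenever $\gamma_0\in\cM^1$ commutes with rotations.
\end{lemma}

\begin{proof}
Note that $Y=120\,hFw^2$ and $U=120\,hF^2w^3$. Introduce
\[
\cE=\int\Big(\frac h2(\Pi+\Theta)-\frac1{10}YJ+U\mu\Big)=h\int\Big(\frac12(\Pi+\Theta)-12Fw^2J+120F^2w^3\mu\Big).
\]
By \eqref{CS}, $12Fw^2|J|\le\frac25\Pi+90F^2w^4\mu$. Hence
\begin{equation}\label{coercive}
\frac h{10}\int(\Pi+\Theta)\le\cE\le\int\big(h(\Pi+\Theta)+2U\mu\big).
\end{equation}
Since $\int U\mu\le\int m\mu/r=P/4$, we have $\cE\lesssim E_1$ at $t=1$.

By \eqref{radial-laws}, $\frac d{d\tau}\int U\mu=\int(U_\tau\mu+hU_rJ)$, the terms with $U_m$ having cancelled. Together with Lemma \ref{lem-virial} and $\partial_\tau h=-h$, this yields
\begin{align*}
\frac{d\cE}{d\tau}+\frac\cE2\le\int\Big\{&-\frac h4\Theta-\frac h{40}(9-8z^3)\Pi+\Big(hF+hU_r-\frac{Y_\tau}{10}-\frac Y{20}\Big)J\\
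&+\Big(U_\tau+\frac U2-\frac{YF}{10}\Big)\mu\Big\}.
\end{align*}
We insert \eqref{partials} and use $1-(1+3w)z^3=w^2(6-8w+3w^2)$. With $q=1-5w+10w^2>0$, the result is
\begin{equation}\label{dE}
\frac{d\cE}{d\tau}+\frac\cE2\le-h\int\Big\{\frac\Theta4+\frac{9-8z^3}{40}\,\Pi-w(4+3w^2)\,(Fw)J+12q\,(Fw)^2\mu\Big\}.
\end{equation}

As $|J|\le\sqrt{\mu\Pi}$, the last three terms dominate a quadratic form in $(\sqrt\Pi,Fw\sqrt\mu)$. This form is positive definite provided that
\begin{equation}\label{disc}
w^2(4+3w^2)^2<\tfrac65(9-8z^3)\,q .
\end{equation}
We check \eqref{disc} on $[0,1]$. It is clear at $w=0$. For $0<w\le\frac12$, concavity gives $9-8z^3\ge1+14w\ge16w$, and $q\ge(2\sqrt{10}-5)w\ge\frac54w$. The right side is then at least $24w^2$, while the left side is less than $23w^2$. For $\frac12\le w\le1$, we have $9-8z^3\ge8$ and $q-w^2(2+4w)=(1-w)(1-2w)^2\ge0$. So it is enough that $(4+3w^2)^2<\frac{48}5(2+4w)$. This holds at both endpoints, and the left side is convex.

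By compactness, the right side of \eqref{dE} is at most $-c_1h\int(\Pi+\Theta+F^2w^2\mu)$. By \eqref{coercive}, this is at most $-c_2\cE$, with an absolute $c_2\in(0,\frac12)$. Thus $\cE\lesssim E_1t^{-1/2-c_2}$, and \eqref{coercive} gives the lemma with $b_0=\frac12-c_2$.
\end{proof}

The last lemma of this section needs no symmetry. It shows that any exponent below $1/2$ improves itself. The same threshold appears in a small data bootstrap in \cite{Xie}.

\begin{lemma}\label{lem-improve}
Let $\gamma_0\in\cM^1$, $0<b<\frac12$ and $1<T_*\le\infty$. Suppose that $\|v(t)\|_{H^1}^2\le Nt^b$ on $[1,T_*)$. Then
\begin{equation}\label{loggrowth}
\|v(t)\|_{H^1}\le C(N,b)\log(2t)\qquad\text{on }[1,T_*).
\end{equation}
\end{lemma}

\begin{proof}
Here the constants depend on $N$ and $b$. By \eqref{eq-v}, \eqref{poisson} and Cauchy--Schwarz,
\[
|\partial_t\sqrt{n_r}|\lesssim t^{-2}r^{-1}\big(k_r\star|\nabla v|^2\big)^{1/2}.
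\]
Since $\|k_r\|_{L^3}\lesssim r^{-2}$, we get $\|\partial_t\sqrt{n_r}\|_{L^6}\lesssim r^{-2}t^{-2+b/2}$. Also $\|\sqrt{n_r}\|_{L^6}\le\|v\|_{L^6}\lesssim t^{b/2}$. We use the latter bound up to time $r^{-2}$ and the former afterwards. With Young's inequality for $r\ge1$, this gives
\[
\|n_r(t)\|_{L^3}\lesssim\min\{t,r^{-2}\}^b\quad(r\le1),\qquad\|n_r(t)\|_{L^3}\lesssim r^{-2}\quad(r\ge1).
\]
In particular $\int_0^\infty\|n_r\|_{L^3}\,dr\lesssim1$, because $b<\frac12$.

By \eqref{poisson}, $|\nabla\phi|\lesssim\int_0^\infty n_r\,dr$. For $r\le r_1$, the product $n_rn_{r_1}$ varies by a bounded factor on balls of radius $r$, so $n_rn_{r_1}\lesssim k_r\star(n_rn_{r_1})$. Therefore
\[
\int n|\nabla\phi|^2\,dy\lesssim\iint_{r\le r_1}\int n_r^2\,n_{r_1}\,dy\,dr\,dr_1\lesssim\int_0^\infty\|n_r\|_{L^3}^2\,dr\lesssim1+t^{2b-1/2},
\]
provided that $b\neq\frac14$. Differentiating \eqref{eq-v}, we have
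\[
\|\nabla v(t)\|_{L^2}\le\|\nabla v(1)\|_{L^2}+\int_1^t\|v\nabla\phi\|_{L^2}\,\frac{ds}{2s}.
\]
If $b<\frac14$, this is \eqref{loggrowth}. If $b>\frac14$, the hypothesis holds with $b$ replaced by $2b-\frac12$, which doubles the distance to $\frac12$. Finitely many steps bring $b$ below $\frac14$. The value $\frac14$ is avoided by a slight initial increase of $b$.
\end{proof}

\section{Scattering ansatz}\label{sec-ansatz}

From now on the implicit constants may depend on the data. The phase correction is the integral of the potential along rays, as in \cite{HN,NY}:
\begin{equation}\label{def-nu}
\Psi(t,y)=\int_1^t\phi(s,y)\,\frac{ds}{2s},\qquad\nu=e^{i\Psi}v .
\end{equation}
To show that $\nu$ converges, we pair the solution with a truncation of its value at an earlier time. This device is taken from Xie \cite{Xie}. The estimate \eqref{apriori} makes it quantitative.

\begin{lemma}\label{lem-nu}
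For every $\gamma_0\in\cM^1$, there is $\nu_\infty\in L^2$ with $\|\nu(t)-\nu_\infty\|_{L^2}\lesssim t^{-\delta_0/4}$.
\end{lemma}

\begin{proof}
Let $T\ge1$ and $f\in H^1$, and put $f(t)=e^{-i(\Psi(t)-\Psi(T))}f$ for $t\ge T$. Both $v(t)$ and $f(t)$ have constant $L^2$ norm, and the potential cancels in the derivative of their inner product. Hence
\begin{equation}\label{compare}
\|v(t)-f(t)\|_{L^2}^2\le\|v(T)-f\|_{L^2}^2+\int_T^t\|\nabla f(s)\|_{L^2}\|\nabla v(s)\|_{L^2}\,\frac{ds}{2s^2}.
\end{equation}
Choose $f=v(T)\min\{1,T^{1/2}/|v(T)|\}$. Then $|f|\le T^{1/2}$ and $|\nabla f|\le|\nabla v(T)|$. By \eqref{pc}, $\|\nabla\phi\|_{L^2}\lesssim1$, so
\[
\|\nabla f(s)\|_{L^2}\lesssim T^{1/2}\big(1+\log(s/T)\big).
\]
In view of \eqref{apriori}, the integral in \eqref{compare} is $O(T^{-\delta_0/2})$. Next, as in Lions \cite{Lions}, we test $-\Delta\phi=4\pi|v|^2$ against $|v|$ to get $4\pi\int|v|^3\le\|\nabla\phi\|_{L^2}\|\nabla v\|_{L^2}$. Thus
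\[
\|v(T)-f\|_{L^2}^2\le T^{-1/2}\int|v(T)|^3\lesssim T^{-\delta_0/2}.
\]
It follows that $\|\nu(t)-\nu(T)\|_{L^2}\le\|v(t)-f(t)\|_{L^2}+\|f-v(T)\|_{L^2}\lesssim T^{-\delta_0/4}$ for all $t\ge T$.
\end{proof}

\begin{lemma}\label{lem-nu-sharp}
If \eqref{loggrowth} holds with $T_*=\infty$, then $\|\nu(t)-\nu_\infty\|_{L^2}\lesssim t^{-1/2}\log^2(2t)$. If in addition $\gamma_0\in\cM^2$, then
\[
\|v(t)\|_{H^2}\lesssim\log^4(2t),\qquad\|\nu(t)-\nu_\infty\|_{L^2}\lesssim t^{-1}\log^4(2t).
\]
\end{lemma}

\begin{proof}
Hardy's inequality gives $\|\nabla\phi\|_{L^\infty}\le4\|\nabla v\|_{L^2}^2\lesssim\log^2(2t)$. We take $f=v(T)$ in \eqref{compare}. Then $\|\nabla f(s)\|_{L^2}\lesssim\log^3(2s)$, and the first claim follows. For the second, apply $\Delta$ to \eqref{eq-v}. The commutator term satisfies
\[
\frac1{2t}\|(\Delta\phi)v+2\nabla\phi\cdot\nabla v\|_{L^2}\lesssim\frac1t\|\nabla v\|_{L^2}^3\lesssim\frac{\log^3(2t)}t,
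\]
which gives the $H^2$ bound. Finally, we integrate $\|\partial_t\nu\|_{L^2}=\|\Delta v\|_{L^2}/(4t^2)$.
\end{proof}

\section{Proof of Theorems \ref{thm:general} and \ref{thm:radial}}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Set $n_\infty=|\nu_\infty|^2$. Lemma \ref{lem-nu} gives $\|n(t)-n_\infty\|_{L^1}\lesssim t^{-\delta_0/4}$, and the Sobolev inequality gives $\|n(t)\|_{L^3}\lesssim t$. Let $\theta=\delta_0/10$ and $1/p_0=1-2\theta/3$. By interpolation,
\[
\|n(2t)-n(t)\|_{L^{p_0}}\lesssim t^{-(1-\theta)\delta_0/4+\theta}\le t^{-\delta_0/8}.
\]
Summing over dyadic times, we obtain
\begin{equation}\label{n-limit}
\|n(t)-n_\infty\|_{L^p}\lesssim t^{-\delta_0/8},\qquad1\le p\le p_0 .
\end{equation}
Since $n(t,y)=(2t)^3\rho(t,2ty)$, this proves \eqref{decay}.

Let $g_\infty=\frac12|y|^{-1}\star n_\infty$ and $1/q=1/p_0-2/3$. By \eqref{n-limit} and the Hardy--Littlewood--Sobolev inequality, $\|\frac12\phi(t)-g_\infty\|_{L^q}\lesssim t^{-\delta_0/8}$. Hence there is a real function $h_\infty\in L^q$ such that
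\begin{equation}\label{phase}
\Psi(t)=g_\infty\log t+h_\infty+\Psi^r(t),\qquad\|\Psi^r(t)\|_{L^q}\lesssim t^{-\delta_0/8}.
\end{equation}
The dual exponent of $p_0$ satisfies $2p_0'=3/\theta\ge q$. Therefore $|e^{-i\Psi^r}-1|^{2p_0'}\lesssim|\Psi^r|^q$, and
\[
\|(e^{-i\Psi^r}-1)\nu_\infty\|_{L^2}^2\lesssim\|n_\infty\|_{L^{p_0}}\|\Psi^r\|_{L^q}^{q/p_0'}.
\]

Put $u_\infty=\cF^{-1}(e^{-ih_\infty}\nu_\infty)$. By \eqref{def-v} and the formula for the kernel of $e^{it\Delta}$, we have $\cF e^{-it\Delta}u(t)=e^{i\Delta/4t}v(t)$. Consequently,
\begin{equation}\label{final}
\begin{aligned}
&\big\|u(t)-e^{-i(-t\Delta+g_\infty(-i\nabla)\log t)}u_\infty\big\|_{L^2}\\
&\qquad\le\|(e^{i\Delta/4t}-1)v\|_{L^2}+\|\nu-\nu_\infty\|_{L^2}+\|(e^{-i\Psi^r}-1)\nu_\infty\|_{L^2}.
\end{aligned}
\end{equation}
The first term is at most $t^{-1/2}\|\nabla v\|_{L^2}\lesssim t^{-\delta_0/2}$. So all three terms are $O(t^{-\delta})$ for an absolute $\delta>0$.

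Let $\gamma_\infty=\sum_j|u_{\infty,j}\rangle\langle u_{\infty,j}|$. Its momentum density is $n_\infty$. For $\ell^2$-valued functions $f$ and $g$,
\[
\Big\|\sum_j\big(|f_j\rangle\langle f_j|-|g_j\rangle\langle g_j|\big)\Big\|_{\fS^1}\le\big(\|f\|_{L^2}+\|g\|_{L^2}\big)\|f-g\|_{L^2},
\]
and so \eqref{final} implies \eqref{modified}. As for uniqueness, \eqref{modified} forces $n_\infty$ to be the $L^1$ limit of the momentum densities of $\gamma(t)$. This determines $g_\infty$, and then $\gamma_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:radial}]
Let $v_*$ correspond to $\gamma_*$. By Lemmas \ref{lem-radial} and \ref{lem-improve}, $\|v_*(t)\|_{H^1}\lesssim\log(2t)$. Choose $N>0$ with $\|v_*(t)\|_{H^1}^2\le\frac14Nt^{1/8}$ for $t\ge1$. Then choose $T_0>1$ with
\[
C(N,\tfrac18)^2\log^2(2t)\le\tfrac12Nt^{1/8}\qquad\text{for }t\ge T_0 .
\]
If $\varepsilon$ is small, continuous dependence gives $\|v(t)\|_{H^1}^2\le\frac12Nt^{1/8}$ on $[1,T_0]$. By Lemma \ref{lem-improve}, there can be no first time $T_*>T_0$ at which $\|v(T_*)\|_{H^1}^2=NT_*^{1/8}$. Hence \eqref{loggrowth} holds for all $t\ge1$.

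Let $\kappa=\frac12$ in case (i) and $\kappa=1$ in case (ii). In what follows, bounds by powers of $t$ are understood up to powers of $\log(2t)$. Lemma \ref{lem-nu-sharp} gives $\|n(t)-n_\infty\|_{L^1}\lesssim t^{-\kappa}$, while $\|n(t)\|_{L^3}$ grows at most like $\log^2(2t)$. Interpolating on dyadic intervals as before, we get
\[
\|n(t)-n_\infty\|_{L^p}\lesssim t^{-(1-\theta)\kappa},\qquad\frac1p=1-\frac{2\theta}3,\qquad0\le\theta<1 .
\]
Thus $n(t)$ converges in $L^p$ for $1\le p<3$. In case (ii) we also have $\|n(t)\|_{H^2}\lesssim\|v(t)\|_{H^2}^2$, which is bounded by a power of $\log(2t)$. Applying $\|f\|_{L^\infty}\lesssim\|f\|_{L^1}^{1/7}\|f\|_{H^2}^{6/7}$ to $f=n(2t)-n(t)$ shows that $n(t)$ converges in $L^\infty$. This proves \eqref{decay} in the stated ranges, with no logarithmic loss.

It remains to revisit \eqref{final}. Its first two terms are $O(t^{-\kappa})$, by Lemma \ref{lem-nu-sharp} and the bound $\|(e^{i\Delta/4t}-1)v\|_{L^2}\lesssim t^{-\kappa}\|v\|_{H^{2\kappa}}$. For the third, take $\theta>0$ small and $1/q=1/3-2\theta/3$. As in \eqref{phase}, $\|\Psi^r\|_{L^q}\lesssim t^{-(1-\theta)\kappa}$. Since $q>3$, we have $2q/(q-2)<6$, and therefore
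\[
\|(e^{-i\Psi^r}-1)\nu_\infty\|_{L^2}\le\|\Psi^r\|_{L^q}\|\nu_\infty\|_{L^{2q/(q-2)}}\lesssim t^{-(1-\theta)\kappa}.
\]
As $\theta$ is arbitrarily small, \eqref{modified} holds for every $\delta<\kappa$.
\end{proof}

\end{document}
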